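\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lessapprox}

\begin{document}

\title[Blow-up for the periodic two-dimensional Benjamin-Ono equation]{Finite-time Blow-up for the Periodic Two-dimensional Benjamin-Ono Equation with Smooth Data of Small Mass and Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth solutions of the two-dimensional Benjamin-Ono equation
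$$u_t+\mathcal H\Delta u+uu_x=0,\qquad (x,y)\in\T^2,$$
can blow up in finite time, however small their mass and energy are. The solutions that we construct stay uniformly small and remain bounded in $H^s(\T^2)$ for every $s<1$, while their $H^1$ norm tends to infinity. The singularity is produced by an infinite chain of resonant three-wave interactions.
\end{abstract}

\maketitle

\section{Introduction}

We study the initial value problem (IVP) for the two-dimensional Benjamin-Ono (BO) equation
\begin{align}
\left.\begin{array}{rl}u_t+\mathcal H\Delta u+uu_x&\hspace{-2mm}=0,\qquad (x,y)\in\T^2,\\ u(x,y,0)&\hspace{-2mm}=u_0(x,y).\end{array}\right\}\label{BO}
\end{align}
Here $u$ is real, $\T^2=\mathbb R^2/(2\pi\Z)^2$, and $\mathcal H$ is the Hilbert transform in $x$, with symbol $-i\sgn\xi$. The equation goes back to Pelinovsky and Shrira \cite{PS} and is also known as the Shrira equation. Its solitary waves were studied by Esfahani and Pastor \cite{EP}. Smooth solutions with zero mean in $x$ conserve the mass and the energy,
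$$\int_{\T^2}u^2,\qquad \int_{\T^2}\tfrac12|D_x^{-1/2}\nabla u|^2+\tfrac16u^3,$$
and the scaling of the equation leaves the mass invariant.

In one dimension no singularity can form. Molinet \cite{M} proved that the periodic BO equation is globally well-posed in $L^2(\T)$, and G\'erard, Kappeler and Topalov \cite{GKT} extended this to $H^s(\T)$, $s>-1/2$.

In two dimensions the periodic theory is local. Bustamante, Jim\'enez Urrea and Mej\'ia \cite{BJM} established local well-posedness of \eqref{BO} in $H^s(\T^2)$ for $s>7/4$. Schippa \cite{S} and Ria\~no \cite{R} reached $s>3/2$. For the related equation on $\mathbb R^2$ with a Riesz transform in place of $\mathcal H$, M\'endez and Ria\~no \cite{MR} proved conditional instability of the solitary wave. A main reason for lowering $s$ is that a local theory in the energy space would make every smooth solution of small mass global. We prove that this conclusion is false.

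\begin{Theorem}\label{TP}
Let $\delta>0$ and $0\le s_0<1$. There are a time $T\in(0,\delta)$ and a real function $u_0\in H^\infty(\T^2)$, with $\int_0^{2\pi}u_0(x,y)\,dx=0$ for all $y$, such that the IVP \eqref{BO} has a solution $u\in C([0,T);H^\infty(\T^2))$ satisfying
$$\lim_{t\to T}\|\partial_xu(t)\|_{L^2}=\infty,\qquad
\sup_{0\le t<T}\Big(\|D_x^{-1/2}\nabla u(t)\|_{L^2}+\sum_{p\in\Z^2}|p|^{s_0}|\widehat u(p,t)|\Big)\le\delta .$$
Moreover, $u$ is bounded in $H^s(\T^2)\cap C^s(\T^2)$ for every $0\le s<1$.
\end{Theorem}

\begin{remark}
It follows that \eqref{BO} has no local theory with persistence of regularity, and lifespan depending on the norm, in the energy space or in $H^s$, $s<1$. Our data are large in $H^1$. We do not know whether data that are small in $H^s$ for some $s>1$ can blow up.
\end{remark}

Two waves whose frequencies $k,k'$ have positive first coordinates are resonant when $k\cdot k'=0$. A wave of frequency $K$ therefore amplifies tiny seeds placed at the legs of a right triangle with hypotenuse $K$. By a succession of such decays through small angles we split a wave into two orthogonal halves, almost without loss. The halves then merge into a wave of frequency close to $\sqrt2|K|$. This cycle can increase the interaction rate by a factor close to $2^{1/4}$, so infinitely many cycles fit into a finite time. Each interaction must be stopped before it reverses. We do this with \emph{gates}, very weak waves of much lower frequency, orthogonal to one of the interacting waves. Seeds and gates all come from the smooth initial datum.

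The main difficulty is to control the other Fourier modes, since every wave in the chain has many other instabilities. We choose the frequencies at random and prove that the spectrum stays near a sparse set. Near this set a gauge transformation removes the loss of derivative, and the only resonances are those we put there. Away from it we prove that a Fourier mode is amplified by a bounded number of cycles.

Several ideas come from earlier work. Chains of resonances on $\Z^2$ were introduced in \cite{CKSTT} for the cubic Schr\"odinger equation, for which Chen \cite{Ch} has used trees of right triangles to obtain growth in infinite time. The view of a cascade as a circuit of quadratic interactions is due to Tao \cite{T2}. Layers that amplify the seeds of the next layer are used for the Euler equations in \cite{CM,ABC}; see also \cite{Z}. The strong effect of weak low frequencies on high ones was exploited by Koch and Tzvetkov \cite{KT}. Our gauge is a directional version of Tao's \cite{T1}, confined to non-resonant zones as in \cite{PaS}.

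Section 2 fixes the notation. In section 3 we choose the frequencies (Lemma \ref{gen}). Section 4 contains the gauge transformation (Lemma \ref{gauge}), and section 5 the a priori estimates near the sparse set and away from it (Lemmas \ref{near} and \ref{far}). In section 6 we solve the reduced system and prove Theorem \ref{TP}.

\section{Notation}

\subsection{} We identify $\Z^2$ with $\Z[i]$. The first coordinate of $p$ is $\xi_p$, and $p\cdot q$ is the Euclidean product. The orthogonal projection on the line of angle $\theta$ is $\Pi_\theta r=(r+e^{2i\theta}\bar r)/2$. A lattice vector is primitive if its coordinates are coprime.

\subsection{} We write $e_p=e^{ip\cdot(x,y)}$, $\langle f,g\rangle=(2\pi)^{-2}\int f\bar g$ and $u_p=\langle u,e_p\rangle$. The projection on $|p|\le R$ is $P_R$. With $\omega(p)=\sgn(\xi_p)|p|^2$, the equation reads
$$\dot u_p=-i\omega(p)u_p-\tfrac i2\xi_p(u^2)_p,$$
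and $u_p=0$ whenever $\xi_p=0$. Smooth solutions, also with a smooth force, exist locally, are unique, depend continuously on the data, and persist while $\|u\|_{W^{1,\infty}}$ is bounded. This follows from \cite{K} and the energy estimate in \cite[section 4]{BJM}.

\subsection{} According to the signs of the first coordinates, $\omega(P+k)-\omega(P)-\omega(k)$ equals
$$\pm2P\cdot k,\qquad \pm2(P+k)\cdot k\qquad\text{or}\qquad\pm2P\cdot(P+k).$$
The last case occurs when $\xi_P\xi_{P+k}<0$. The two lines and the circle on which these functions of $P$ vanish are the \emph{resonant curves} of $k$.

\subsection{} Let $j_0$ be a large integer. At a scale $\rho\ge1$ we put $\bar\rho=\max\{\rho,2^{j_0}\}$ and
$$L=\log\log\bar\rho,\qquad \nu=\log\log L,\qquad \Xi=\exp(L^6).$$
We also use a sequence $\ep_j$ decreasing to $0$, with $\ep_{j^2}/\ep_j\to1$ and $\ep_j-\ep_{j+1}=o(\ep_j/j)$. At the scale $\rho$ we write $\ep=\ep_{\lceil\log\bar\rho\rceil}$ and $\kappa=\ep/1000$. We set
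$$M_j=2^{j\ep_j/2},\qquad\gamma_j=M_j^{\ep_j^2},\qquad H_j=M_j^{\ep_j^3}.$$
An argument at the scale $\rho$ uses these parameters only at scales whose logarithms lie between $(\log\rho)^{1/2}$ and $(\log\rho)^2$. There $L$ changes by a bounded factor, and $\nu,\ep$ by factors $1+o(1)$, so we do not distinguish their values.

\subsection{} The constants $C,c$ are absolute, and $C_\ep,c_\ep$ depend only on $\ep$. We take $\ep_j$ to decrease so slowly that the finitely many functions $C_\ep$, $1/c_\ep$ that occur are at most $\log\nu$. Then we take $j_0$ large. The notation $A\la B$ means $A\le\rho^{C_\ep/\nu}B$ at the scale in question, and $A\approx B$ means $A\la B\la A$. Such a loss is absorbed by any gain $\rho^{-c_\ep}$.

\section{Choice of the Frequencies}

In this section we construct the frequencies of the cascade and show that they have no accidental resonances. We begin with two arithmetic facts.

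\begin{lemma}\label{arith}
{\rm(i)} Let $H$ be large and $1\le m\le H^C$. Every direction is within $1/H$ of that of a primitive vector $v$ such that $1<|v|\le H^3$ and $|v|^2$ is coprime to $2m$.

{\rm(ii)} Let $v_0,v$ be primitive, with $|v|^2$ coprime to $2|v_0|^2$. Let $\theta=\arg v$, $\tilde v=i\bar v_0v^2$ and $K\in\Z v_0$. Then the line $\Pi_\theta K+\mathbb R\tilde v$ contains lattice points $k$, and they satisfy $k\cdot(K-k)=-|k-\Pi_\theta K|^2$.
\end{lemma}

\begin{proof}
(i) Take the larger coordinate to be $\pm2^e$ with $2^e\sim H^2$, and the other one odd in an interval of length $\sim H$. Each odd prime factor of $m$ excludes at most two residue classes. If there are $w$ such primes, inclusion-exclusion leaves at least $cH3^{-w}-C3^w$ choices, and $3^w=H^{o(1)}$.

(ii) The vector $\bar v_0v^2$ is primitive, and $\Pi_\theta K\cdot\bar v_0v^2=(K\cdot v)(v_0\cdot v)$ is an integer. This gives the lattice points. The identity holds because $2\Pi_\theta K-K$ is parallel to $\bar v_0v^2$.
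\end{proof}

\subsection{The cycles}
Fix a large integer $n_0$ and let $\sigma=\pi/(4n_0)$. Cycle $j\ge j_0$ starts from a vector $K_j$ of modulus $N_j$. It uses the angles
$$\theta_1=2\sigma,\quad\theta_2=3\sigma,\quad\theta_i^\pm=\pm(i+1)\sigma\ \ (3\le i\le n_0-2),\quad\theta_*=\pi/4+\sigma/2,$$
each increased by a random number in $[0,\sigma^3]$. With $k_2^\pm=k_2$, $A=k^+_{n_0-2}$ and $B=k^-_{n_0-2}$, we put
$$k_1=\Pi_{\theta_1}K_j,\quad k_2=\Pi_{\theta_2}k_1,\quad k_i^\pm=\Pi_{\theta_i^\pm}k_{i-1}^\pm,\quad a=\Pi_{\theta_*}A,\quad b=B-\Pi_{\theta_*}B.$$
These are $n_0-1$ stages of \emph{decays}. Each decay splits a \emph{parent} into a \emph{daughter} $k$ and the orthogonal complement $k'$. Finally,
$$K_{j+1}=a+b,\qquad K_{j+1}'=a'+b'.$$
The vectors $k,k',K_{j+1},K'_{j+1}$ are the \emph{principal letters} of the cycle. Each has positive first coordinate, and both its coordinates have size $\sim N_j$. We have $\arg K_{j+1}=\sigma/2+O(\sigma^2)$ and
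\begin{align}
N_{j+1}=\sqrt2\,(1+O(\sigma))N_j,\qquad\text{so that}\qquad N_j^{0.9\ep}\le M_j\le N_j^{1.1\ep}.\label{growth}
\end{align}
The constants in $O(\cdot)$ are here independent of $n_0$.

To obtain lattice points, we replace each direction by a vector from Lemma \ref{arith}(i) with $H=H_j$. Suppose that $K_j$ is a multiple of a primitive $v_0$ with $|v_0|\le H_j^C$. Choose $v_1$ with norm coprime to $|v_0|^2$, let $\tilde v=i\bar v_0v_1^2$, and choose $v_2$ with norm coprime to $|\tilde v|^2$. Then $\tilde v\cdot v_2$ is coprime to $|v_2|^2$, since a Gaussian prime dividing both $v_2$ and $\tilde v\cdot v_2$ would divide $\tilde v\bar v_2$. Choose the remaining vectors with norms coprime to $\tilde v\cdot v_2$, and let $D$ be the product of these norms and $|v_2|^2$.

By Lemma \ref{arith}(ii), we can move $k_1$ along $\tilde v$ by $O(H_j^C)$ to a lattice point with $D\mid k_1\cdot v_2$. All later projections are then lattice points, and $K_{j+1}$ is a multiple of a primitive vector of modulus at most $H_j^C$. All the triangles are exactly right, except that $k_1\cdot k_1'=O(H_j^C)$. We still call $k_1$ and $k_1'$ orthogonal.

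To each of $k_2$, $k_2'$, $k_i^\pm$ $(i\ge3)$, $b$, $K_{j+1}$, $K'_{j+1}$ we attach a \emph{gate} $l$. It is an exactly orthogonal lattice vector with $\xi_l>0$ and $|l|=\lambda M_j+O(H_j^C)$, where $\lambda\in[1,2]$ is random. The gate of $b$ is also the gate of $a'$. If $l$ is the gate of $k$, then $k+l$ is the \emph{partner} of $k$.

For every gate and every integer $1\le h\le2j^{23}+1$ we choose two \emph{helpers} $p_h$ and $p_h'=l-p_h$. To do so we apply Lemma \ref{arith} to $l$, and to the direction obtained by turning $l$ away from the horizontal axis through a random angle in $[\sigma/8,\sigma/4]$. We pick the lattice point so that
\begin{align}
2p_h\cdot p_h'=-2\pi h\gamma_j/j^2+O(\gamma_j^{2/3}).\label{detune}
\end{align}

Principal letters and partners are \emph{main letters}, of size $\sim N_j$. Gates and helpers are \emph{control letters}, of size $\sim M_j$. The \emph{designed triads} are the decays and the triples $(a,b,K_{j+1})$, $(a',b',K'_{j+1})$, $(k,l,k+l)$ and $(p_h,p_h',l)$. The first vector $K_{j_0}$ has modulus $\sim2^{j_0/2}$ and a random direction near $\sigma/2$. With its gate, partner and helpers it forms cycle $j_0-1$, and we put $N_{j_0-1}=N_{j_0}$.

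\subsection{Words}
Let $\cW_\ell$ be the set of sums of at most $\ell$ letters with signs, and let $d_\ell(p)=\dist(p,\cW_\ell)$. A \emph{word} is an element of $\cW_{L^4}$, and $\len$ is its number of letters. There are at most $\Xi$ words at each scale.

The \emph{generators} are $K_{j_0}$, the daughters, the gates and the $p_h$. Every letter is an integer combination of boundedly many generators. A word \emph{contains} the generators that have nonzero coefficient in it. We put
$$d(p)=1+\dist\big(p,\{\text{sums of at most $L^2$ signed letters of modulus}\le|p|^2\}\big).$$

Certain words lie on a resonant curve, or very near it, by construction. We call them \emph{exceptional}.
\begin{itemize}
\item For the line $m^\perp$, where $m$ is a principal letter or a gate, they are the integer combinations of the principal letters and gates orthogonal to $m$ by construction.
\item For the circle with diameter $[0,k]$, where $k$ is principal, they are the legs of the designed triads with hypotenuse $k$, and the points of $\Z l\cup(k+\Z l)$. Here $l$ is the gate of $k$, or $0$ if there is none.
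\end{itemize}
The other curves are treated by translation and reflection. The curves of a partner $k+l$ have the same exceptional words as those of $k$.

A triple $(Q',k,Q)$ with $Q=Q'+k$ is \emph{forced} in two cases. Either it is a designed triad up to signs, or $k=\pm m$ and $\{Q,Q'\}=\pm\{P,P+m\}$, where $m$ is a principal letter or a gate, $P$ is exceptional for $m^\perp$, $\xi_P>0$, and $P$ contains a principal generator.

\begin{lemma}\label{star}
Join $Q$ to $Q'$ when $(Q',Q-Q',Q)$ is forced. A component of this graph either consists of signed letters, or contains none and is a star with boundedly many vertices.
\end{lemma}

\begin{proof}
For each pair of orthogonal axes in the construction, consider the group generated by the principal letters and gates on those axes. Comparing generators, two such groups share at most the multiples of one principal letter. If $P$ is a letter, then $(P,m,P+m)$ is designed.

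Suppose that $P$ is not a letter. Then $P+m$ has the nonzero components $P$ and $m$. It is not a partner or a multiple of a principal letter, since the component $m$ would force $P$ to be a letter. So $P+m$ lies on no axis and in no other group. A second representation $P'+m'$ would give $P=m'$. Hence $P$ is the only neighbour of $P+m$.
\end{proof}

In the next lemma $\vartheta_p=(\Xi(1+|p|))^{-C_0}$, with $C_0$ a large constant.

\begin{lemma}\label{gen}
The parameters can be chosen so that the following hold at all dyadic scales.

{\rm(G1)} If a word $w$ contains a generator of modulus $S$, then $|w|\ge\Xi^{-C}S$ and $|\xi_w|\ge\vartheta_0|w|$.

{\rm(G2)} Let $w,w'$ be words and $l=w'+p\in\Z^2$, with $|p|\le|w|^{c\ep^4}$ and $0<|l|\le2\vartheta_p^2|w|$. Then $|w\cdot l|\ge2\vartheta_p|w||l|$, unless $l$ is \emph{of gate type}. This means that, for some $j$, $w'$ contains a gate and no helper of cycle $j$; the ratios $|l|/M_j$ and $|w|/N_j$ lie between $\vartheta_p^C$ and $\vartheta_p^{-C}$; and $w$ contains no control generator of size $\sim|w|$.

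{\rm(G3)} Let $\Gamma$ be a resonant curve of a main letter, or a resonant line of a gate, of cycle $j$. Let $w$ be a word with $|w|\le N_j^\nu$, and let $p\in\Z^2$, $|p|\le H_j^c$. There is an exceptional word $P$ with $\len P\le C(1+\len w)$ and
$$\dist(w+p,\Gamma)\ge\vartheta_p|w+p-P|.$$
If $\Gamma$ belongs to a partner $k+l$ and $P\notin\{0,\pm k\}+\Z l$, the distance is also at least $\vartheta_pM_j$.

{\rm(G4)} Let $\pm k$ be a letter of cycle $j$. Let $Q,Q'\in\Z^2$ be within $H_j^c$ of $\cW_{L^3}$, with $|Q-Q'-k|\le3M_j^{0.3}$, and suppose that $(Q',k,Q)$ is not forced. Then $|\omega(Q)-\omega(Q')-\omega(k)|$ is at least
\begin{itemize}
\item[(i)] $N_j^{0.99}$, if $k$ is main and $N_j^{0.4}\le|Q|,|Q'|\le N_j^3$;
\item[(ii)] $M_j^{0.99}$, if $k$ is a gate and $N_j^{0.9}\le|Q|\le N_j^{1.1}$, and even $N_j^{0.8}$ if in addition $Q\ne Q'+k$;
\item[(iii)] $M_j^{0.99}$, if $k$ is a control letter, $M_j^{0.45}\le|Q|,|Q'|\le M_j^3$, and the controls of cycle $j$ in the word of $Q'$ add up to $0$ or to a signed helper.
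\end{itemize}

{\rm(G5)} Let $\ell\le L$, $d_\ell(Q_0)\le\rho^{1+2/\nu}$ and $d_{\nu^{100}\ell}(Q_0)\ge\rho$. Call a cycle with $N_j\le\rho^{\ep^{-5}}$ \emph{struck} if it has a curve as in {\rm(G3)}, belonging to a letter of modulus at least $\rho^{1/2}$, that passes within $\rho^{1-\ep^2}$ of a point of $Q_0+\cW_{\nu^{70}}$ of modulus at most $\rho^{\nu/3}$. Then the number of struck cycles is bounded by an absolute constant.

{\rm(G6)} Every letter $k$ of cycle $j$ satisfies $|k\cdot l|\ge j_0^{-1}|k||l|^{1/2}d(l)^{-3}$ for $0<|l|\le\exp(L(N_j)^7)$.
\end{lemma}

\subsection{Proof of Lemma \ref{gen}}
The series $\sum|l|^{-1/2}d(l)^{-3}$ is bounded. So (G6), with a margin of a factor 2, excludes a set of directions of measure $O(1/j_0)$, which depends only on the cycles before $j/10$. We draw the parameters uniformly, cycle by cycle, conditioning first the principal angles and then each helper angle on this event. The conditioning multiplies the probabilities below by at most $\Xi$.

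Up to relative errors $O(1/H_j)$, the letters are given by the formulas with exact angles and no rounding. We vary the parameters in three ways.
\begin{itemize}
\item We vary the last angle $\theta$ on which a word depends. The word is then $q+\Pi_\theta r$, where $q$ is fixed and $r$ is an integer combination of the parents projected at that angle.
\item We vary the factor $\lambda$ of a gate.
\item We rotate all principal angles of a cycle and dilate all its factors $\lambda$. This multiplies its control letters by a complex number $\zeta$.
\end{itemize}

By the Remez inequality \cite{BG}, a polynomial of bounded degree in boundedly many variables is smaller than $\delta$ times its largest coefficient on a subset of measure at most $C\delta^c$ of a fixed box. The same holds for trigonometric polynomials. In particular, a polynomial expression with integer coefficients in the principal letters of boundedly many consecutive cycles either vanishes identically or, outside such a set, is at least $\delta$ times its natural size.

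We take $\delta$ to be a small power of $\vartheta_p$, or $\delta=\rho^{-c_\ep}$ for (G5). The probabilities of the excluded events are then summable over words, offsets $p$ and dyadic scales, with a small sum. It therefore suffices to exhibit a large coefficient in each case.

We often \emph{discard} small generators. Given boundedly many relative sizes, after replacing $\delta$ by a bounded power we may assume that each is either at least $\delta$ or at most $\delta^C$. Generators of the second kind are treated as errors.

\emph{Proof of} (G1) \emph{and} (G2). For (G1), vary the last generator that remains after discarding.

For (G2), let $j_w$ and $j_l$ be the last cycles remaining in $w$ and $l$. If $j_w\ge j_l+2$, or if no generator remains in $l$, we vary $w$ with $l$ fixed. Otherwise the last generator of $l$ is a control, because $|l|$ is much smaller than $|w|$, and no control of that cycle remains in $w$. If $l$ contains a helper of that cycle, we vary its angle. If $j_l\ge j_w+2$, we vary $\zeta$. What is left is the gate type.

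\emph{Proof of} (G3). We use only that $p$ is determined by the cycles up to $j-3$, and that $|w+p-P|$ is zero or at least one. In this generality the estimate holds with a factor $\delta^C$, outside an event of probability $\Xi^C\delta^c$.

Let $X=w+p$. Let $j'$ be the last cycle among $j$ and those of the principal generators of $w$. First omit the controls of the cycles from $j'-2$ on, and replace a partner by its principal letter. A line then has normal $k$ or $ik$, with $k$ principal. Let $\theta$ be the last principal angle involved and $z=e^{2i\theta}$. Write
$$X=q+\Pi_\theta r=\alpha+\beta z,\qquad k=\alpha_0+\beta_0z.$$
(If only $K_{j_0}$ is involved, rotate it instead.)

For a line we have
$$X\cdot k=\alpha\cdot\alpha_0+\beta\cdot\beta_0+\operatorname{Re}\big((\beta\bar\alpha_0+\beta_0\bar\alpha)z\big).$$
If $\beta_0=0$, the coefficient of $z$ is large. If $k$ lies on an axis of $\theta$, we use $X\cdot e^{i\theta}=(q+r)\cdot e^{i\theta}$ and $X\cdot ie^{i\theta}=q\cdot ie^{i\theta}$. These are small only when $X$ is near the exceptional word $\Pi_\theta r-r$ or $\Pi_\theta r$, respectively.

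If $k$ is $a+b$ or $a'+b'$, then $2\alpha_0=A+B$ and $2\bar\beta_0=\pm(A-B)$ have different moduli. The coefficient of $z$ vanishes for one value of $\alpha$. There the constant term is $(1-|\alpha_0/\beta_0|^2)\,\beta\cdot\beta_0$, with $i\beta_0$ in place of $\beta_0$ for the normal $ik$. The functions $|A|^2$, $|B|^2$, $A\cdot B$ of the angles are linearly independent. So this term vanishes identically only when $X=0$, or when the normal is $ik$ and $X\in\Z k$.

For a circle write $2X-k=\alpha'+\beta'z$. Then $\beta'\ne0$ by parity. The coefficient of $z$ in $|2X-k|^2-|k|^2$ vanishes for one value of $\alpha'$, and there the constant term is
$$|\beta'|^{-2}(|\beta'|^2-|\alpha_0|^2)(|\beta'|^2-|\beta_0|^2).$$
This vanishes identically only if $\bar\beta'=\pm\alpha_0$ or $\beta'=\pm\beta_0$. When $\beta_0\ne0$, this follows from the same linear independence. When $\beta_0=0$, we compare $|r|^2$ and $|k|^2$ through the quantity $4\alpha\bar\beta$ for their own last angle. It equals $K^2$ for $\Pi K$, $-K^2$ for $K-\Pi K$, $\pm(A^2-B^2)$ for the two sums, and $c_2K(2c_1A+c_2K)$ for $c_1A+c_2\Pi K$. Equality forces $r=\pm k$. The resulting points $X$ are $0$, $k$ and the designed legs.

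This proves the estimate unless $X$ is within $\delta^CN_j$ of an exceptional $P$. In that case, by (G1), $X-P$ is independent of the last three cycles. The distance to $\Gamma$ is then given to first order by $n\cdot(X-P)$, where the normal $n$ is parallel to $k$, to $ik$, or to the difference of two legs. Its direction is random, and the estimate follows.

Now restore the omitted controls, including the gate of a partner, and let $M$ be their largest size. Either they can be discarded, or it suffices to prove $\dist(X,\Gamma)\ge\delta^CM$. If a helper, or a control of a cycle after $j'+2$, is present, we move $X$ on a circle whose radius is random independently of $\Gamma$.

Otherwise $X$ is close to $P$ and we vary the $\lambda$ of a gate $l$. Let $n_l$ be its coefficient in $X$. The distance changes at a rate proportional to $n_l\,n\cdot l$. By the case already proved, $n\cdot l$ is large unless it vanishes by construction, and in that case we absorb $n_ll$ into $P$. For the gate of a partner and $P\notin\{0,\pm k\}+\Z l$, the rate is proportional to $P\cdot l$ for a line and to $(1-2n_l)P\cdot l$ for a circle. Both are large.

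\emph{Proof of} (G4). In (i), the mismatch $Q-Q'-k$ changes the phase by $O(|Q|M_j^{0.3})$. So (G3) suffices unless $k$ is principal and $Q'$ is within $M_j^{0.4}$ of an exceptional word. The triple is then a forced one with $Q,Q'$ displaced by $O(M_j^{0.4})$, and the displacements depend only on the cycles before $j/2$. Up to $O(M_j^3)$ the phase is
$$2(r\cdot e^{i\theta})(p\cdot e^{i\theta})+2(r'\cdot ie^{i\theta})(p'\cdot ie^{i\theta}).$$
Here $r,r'$ are nonzero combinations of the parents, one of them a signed parent, and the lattice vectors $p,p'$ are not both zero. Rotating the parents shows that this can vanish identically only if $r\cdot r'\equiv0$, which is false.

In (ii), the case $Q=Q'+k$ is (G3). If $p=Q-Q'-k\ne0$, the phase is $\pm2Q'\cdot(k+p)+O(M_j^2)$. By (G2), $|Q'\cdot p|\ge N_j^{0.85}$, and we vary the $\lambda$ of $k$.

In (iii), write $Q'=q+d$, where $d$ is the control part. If a later control remains in $q$, we vary it. Otherwise we replace $(d,k)$ by $(\zeta d,\zeta k)$. The term linear in $\zeta$ has size at least $\Xi^{-C}|q|M_j$. The coefficient of $|\zeta|^2$ vanishes identically in the helper angles only if $d\in\{0,-k\}$ or the triple is designed. This is the analogue of (G3), and we conclude as in (i).

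\emph{Proof of} (G5). Suppose that seven struck cycles are far apart from each other. By (G3), the corresponding points are $P_i+p_i$, with $\len P_i\le\nu^{80}\ell$ and $|p_i|\la\rho$. The differences $p_i-p_{i'}$ are words. The events below depend only on these words, the $P_i$ and the curves, and not on $Q_0$.

Take $\rho$ as the unit of length and discard. We may then assume that each $p_i$ is within $\delta^C$ of a translated curve $\Gamma_i$, which is either a line or a circle of radius between $1/3$ and $1/\delta$. Choose four curves of the same kind, from cycles $j_1<\dots<j_4$. Two of the lines make an angle at least $\delta$, and two of the circles have very different radii. Hence any two conditions confine $p_1$ to two discs of radius $\delta^{C/3}$. Let $j_*$ be the last cycle remaining in $p_2-p_1$ and $p_3-p_1$.

If $j_*\le j_4-3$, we confine $p_1$ by the first two conditions and apply the general form of (G3) to the fourth. Then $P_4+p_4$ is within $\rho/2$ of $\cW_{\nu^{90}\ell}$, contrary to the hypothesis.

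If $j_*\ge j_4-2$, we vary the last generator. The first three curves stay fixed, and $p_i-p_1=q_i+\zeta d_i$. Here $\zeta$ is a complex variable for a control, and $\zeta=e^{2i\theta}$ for a principal generator. In the latter case each nonzero $|d_i-d_{i'}|$ is much larger than the three radii. If two of the $d_i$ coincide, those two conditions confine their points, and the third point moves off its curve.

Suppose finally that the $d_i$ are distinct. Three lines with unit normals $n_i$ nearly concur only if a determinant is small. Its coefficient of $\zeta$ has modulus $c|\sum_{\rm cyc}n_1^2(d_2-d_3)|$, which is large because $n_1$ is random. Three circles nearly concur only if the Cayley-Menger determinant of their centres and the common point is small. This is a polynomial in $\zeta,\bar\zeta$, equal to
$$-2D_{12}D_{13}D_{23}+O(R^2D_{\max}^2+R^4D_{\max}),$$
where the $D_{ii'}$ are the squared distances of the centres and $R$ is the largest radius. For a suitable $\zeta$ all $D_{ii'}$ are much larger than $R^2$. The first term then dominates, since the two largest distances are comparable. So the polynomial has a large coefficient. \qed

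\section{Linear Estimates}

In this section we introduce the approximating solutions, and construct plane waves adapted to their low frequencies.

\subsection{The approximating problem}
Fix $J\ge j_0$ and use only the cycles up to $J$. Beyond the scale $\exp(J^2)$ we keep $L,\nu,\ep$ constant. Thus the bootstrap hypotheses below involve only polynomial weights.

Let $t_{j_0-1}=t_{j_0}=0$. The interval $[t_j,t_{j+1}]$ consists of one \emph{window} of length $j/(\ep_j^2\gamma_j)$ for each stage of decays, followed by a \emph{merging window} of length $C_1/\gamma_j$. Then $T=\lim t_j$ satisfies $T-t_j\le C_\ep j/\gamma_j$.

For a main letter $k$ of cycle $j$, let $t_k$ be the end of the window in which $k$, or the letter whose partner it is, is created. For $K_{j+1}$ and $K'_{j+1}$ we use the last window of decays, and for $K_{j_0}$ we use $t_k=0$. With a small constant $\mu$, define
$$b_k(t)=\max\big\{N_j^{-1/\ep_j},\min\{1,e^{\mu\gamma_j(t-t_k)}\}\big\},\qquad a_k=C_2\gamma_jN_j^{-1}b_k.$$
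For $K_{j+1}$, $K'_{j+1}$ and their partners, $j\ge j_0$, we multiply $a_k$ by a factor that equals $j^{-10}$ until $t_k$ and rises to $1$ in time $j^{-20}/\gamma_j$. For gates and helpers we put $a_k=\gamma_j^2/N_j$ and $a_k=\gamma_j^2(N_jM_j)^{-1/2}$, respectively. For main letters,
\begin{align}
\int_{-1}^T|k|a_k\,dt\le C_\ep\log|k|.\label{rate}
\end{align}

We produce the initial datum with a force that acts only at negative times. Let $\chi_j$ increase smoothly from $0$ to $1$ on $[-\gamma_j^{-20},0]$. Given numbers $|\zeta_k|\le a_k(0)/2$, let $u$ solve
\begin{align}
u_t+\mathcal H\Delta u+uu_x=F:=2\operatorname{Re}\sum_k\zeta_k\chi_j'(t)e^{-i|k|^2t}e_k,\qquad u(-1)=0,\label{forced}
\end{align}
where $j$ is the cycle of $k$. For $t\ge0$ this is the equation in \eqref{BO}. The mass identity gives $\|u\|_{L^2}\le N_{j_0}^{-1/3}$.

\subsection{The gauge}
We call $Q$ \emph{regular} if it is within $|Q|^{1-\ep^2}$ of a nonzero word, and \emph{shallow} if $d(Q)\le|Q|^{2/\nu}$. Shallow points are regular, and a dyadic annulus contains $\la1$ of them. Let $Q$ be regular with $\xi_Q>0$. With $\vartheta(l)=(\Xi\,d(l))^{-C_0}$, put
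$$G=\big\{l:\ d(l)\le|Q|^{2/\nu},\ \ 0<|l|\le\vartheta(l)^2|Q|,\ \ |Q\cdot l|\ge\vartheta(l)|Q||l|\big\},$$
$$g_Q=\sum_{l\in G}u_le_l,\qquad\phi_Q=\sum_{l\in G}\frac{i\xi_Qu_l}{2Q\cdot l}e_l,\qquad\Phi^1=-\sum_{l\in G}\frac{\xi_Qu_l}{2Q\cdot l+|l|^2-\omega(l)}e_l .$$
The function $\phi_Q$ is real. Let
$$\mathcal R=-\sum_{l\in G}\frac{\xi_Q(F-uu_x)_l}{2Q\cdot l+|l|^2-\omega(l)}e_l-i(\nabla\Phi^1)^2+g_Q\partial_x\Phi^1.$$
Let $\mathcal R'$ be the same expression with $u,F$ truncated at frequency $|Q|^{1/10}$, and with $i\phi_Q$ in place of $\Phi^1$. Its mean is $i\lambda_Q$, with $\lambda_Q$ real. We define
$$\Phi_Q=\Phi^1-\sum_{l\in G}\frac{\mathcal R'_l}{2iQ\cdot l}e_l,\qquad\psi_Q=e_Qe^{\Phi_Q},\qquad z_Q=\langle u,\psi_Q\rangle.$$
For $\xi_Q<0$ we take complex conjugates.

\subsection{Weights and hypotheses}
The first weight records that words containing control letters carry very small amplitudes. Let $Z_j=M_j^{1/500}N_j/M_j$. Give the cost $Z_j$ to the gates and partners of cycle $j$, the cost $Z_j^{1/2}$ to its helpers, and the cost $M_j^{1/L^3}$ to every other letter. Put
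$$V_j(p)=\inf_{w=\sum\pm k_i}M_j^{|p-w|/(L^3\sqrt{M_j})}\prod_i\text{cost}(k_i),\qquad V(p)=\sup_j\min\big\{V_j(p),\ Z_j,\ 1\vee(N_j/|p|)^{6/5}\big\}.$$
Then $V(p)\le2|p|^{4/\ep}$, and $V\la1$ on main letters. By (G1), $V_j\ge Z_j^{1/2}$ within distance $M_j^{1/2}$ of a word containing a control of cycle $j$. Moreover $V_j\ge Z_j$ there, unless those controls add up to a signed helper.

An even function $W\ge1$ with $W(p+q)\le W(p)W(q)$ is \emph{admissible} up to time $t$, with parameter $\Lambda$, if
\begin{itemize}
\item $W\le\Lambda^{\nu^8}$ everywhere, and $W(p)\le2$ for $|p|\le\Lambda^{\nu^{-5}}$;
\item $W(k)\la1$ for control letters, and $W(k)b_k(t)\la1$ for main letters, at the scale $|k|$.
\end{itemize}
We allow $W=\Lambda=1$. We put
$$\Omega(p)=V(p)\min\big\{W(p),\ 1\vee(\Lambda^{10\nu^8}/|p|)^{1/2}\big\}.$$
If $Q=\sum p_i$, then
\begin{align}
\Omega(Q)\le\big(1\vee\max_i|p_i|/|Q|\big)^{1.7}\prod_i\Omega(p_i).\label{tame}
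\end{align}
Let $\Omega^Q$ be the weight obtained by replacing $|p|$ by $|Q|$ in the two quotients above. It is submultiplicative, so $\|f\|_Q=\sum\Omega^Q(p)|f_p|$ is an algebra norm.

We work under the following hypotheses on an interval $[-1,t]$.
\begin{itemize}
\item[(H0)] $|z_k|\le3a_k$ for every letter.
\item[(H1)] For every dyadic $\rho$, $|u_p|\le\rho^{-\nu^{11}}$ if $d_L(p)\ge\rho$.
\item[(H2)$_\Omega$] $\Omega(p)|u_p|\le|p|^{-0.99}$ for all $p$; $\ \Omega(p)|u_p|\le|p|^{-\nu}$ if $p$ is not shallow; and $\Omega(p)|z_p|\le|p|^{-1-\kappa}$ if $p$ is shallow and is not a signed letter.
\end{itemize}
By (H0),
\begin{align}
\Omega(k)|z_k|\le|k|^{-1+\ep^2}\ \text{ for main letters},\qquad\Omega(k)|z_k|\le|k|^{-1+1/400}\ \text{ for control letters}.\label{letters}
\end{align}
By (H1), the coefficients with $d_L(p)\ge|Q|^{1/\nu}$ contribute $O(|Q|^{-c\nu^{10}})$ at the scale $|Q|$. This is negligible even after multiplication by the weights, and we omit such terms in Lemmas \ref{gauge} and \ref{near}.

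\begin{lemma}\label{gauge}
Assume {\rm(H0)}, {\rm(H1)} and {\rm(H2)}$_\Omega$. Let $\xi_Q>0$ and $|Q|\ge\Lambda^{\ep^2}$, and let $Q$ be within $\frac12|Q|^{1-\ep^2}$ of a nonzero word.

{\rm(i)} A frequency $l$ of $u-g_Q$ either satisfies $|Q|\la|l|$ or is of gate type. In the second case $|l|\approx M_j$, $|Q|\approx N_j$ and $\Omega^Q(l)\la\Omega(l)/Z_j$.

{\rm(ii)} We have $\|\langle\nabla\rangle e^{\pm\Phi_Q}\|_Q+|\lambda_Q|\la1$, and $\|\Phi_Q-i\phi_{Q'}\|_Q\le|Q|^{-1/3}$ if $|Q-Q'|\le|Q|^{1/2}$. Up to $O(|Q|^{-\nu^{19}})$, $e^{\pm\Phi_Q}$ is a trigonometric polynomial of degree $|Q|^{\nu^{-19}}$ times a polynomial of degree at most $\nu^{41}$ in the waves $u_le_l$, $F_le_l$ with $|l|\le|Q|$.

{\rm(iii)} For some $\mathcal E_Q$ with $\|\mathcal E_Q\|_Q\le|Q|^{-1/20}$,
$$(\partial_t+\mathcal H\Delta+g_Q\partial_x)\psi_Q=(i|Q|^2+i\lambda_Q+\mathcal E_Q)\psi_Q .$$

{\rm(iv)} For some $\mathcal E'_Q$ with $\|\mathcal E'_Q\|_Q\le|Q|^{-1/4}$,
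$$u_Q=\sum_{|p|\le|Q|^{1/2}}(e^{i\phi_{Q-p}})_p\,z_{Q-p}+\langle u,\mathcal E_Q'e_Q\rangle.$$
\end{lemma}

\begin{proof}
(i) The alternative is (G2). For $l$ of gate type we have $V(l)\ge Z_j$. In $\Omega^Q(l)$, the cycles with $N_{j'}\la|Q|$ contribute $\la1$ because of the quotient $N_{j'}/|Q|$. So do the later ones, because $l$ contains none of their controls.

(ii) Let $\rho_1=|Q|^{\nu^{-20}}$. Since $|(\phi_Q)_l|\le(\Xi d(l))^{C_0}|u_l|/|l|$, hypothesis (H2)$_\Omega$ gives
$$\|\nabla\Phi_Q\|_Q\la1,\qquad\sum_{|l|\le\rho_1}|(\phi_Q)_l|\le\Xi^C,\qquad\|\Phi_Q-iP_{\rho_1}\phi_Q\|_Q\le\rho_1^{-1}.$$
The coefficients of $\exp(iP_{\rho_1}\phi_Q)$ are at most $1$. By Cauchy's estimate they are also at most $\exp(\Xi^C-|p|/\rho_1)$. The weight $\Omega^Q$ is bounded on $|p|\le\rho_1^2$. We expand the other factor to order $\nu^{40}$. This proves the first and last assertions. It also shows, with (G1), that the spectrum of $\psi_Q$ lies in $|p-Q|\le\xi_Q/2$, up to $O(|Q|^{-\nu^{19}})$.

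Next, $\|\Phi_Q-i\phi_Q\|_Q\le|Q|^{-0.9}$. Replacing $Q$ by $Q'$ changes the multiplier in $\phi_Q$ by a relative amount $\la|Q|^{-1/2}$. By (G2), it changes $G$ only at frequencies as in (i), and these contribute $O(|Q|^{-0.9})$.

(iii) On the spectrum of $\psi_Q$ we have $\mathcal H\Delta=-i\Delta$. The left side is therefore $\psi_Q$ times
$$i|Q|^2+(\partial_t+2Q\cdot\nabla-i\Delta)\Phi_Q+i\xi_Qg_Q-i(\nabla\Phi_Q)^2+g_Q\partial_x\Phi_Q .$$
With $\Phi^1$ in place of $\Phi_Q$, this equals $i|Q|^2+\mathcal R$. Every term of $\mathcal R-\mathcal R'$ has a factor $\Phi^1-i\phi_Q$ or a factor of frequency above $|Q|^{1/10}$. By \eqref{tame}, its norm is at most $|Q|^{-0.09}$. The operator $2Q\cdot\nabla$, applied to $\Phi_Q-\Phi^1$, cancels the part of $\mathcal R'$ in $G$. The other terms involving $\Phi_Q-\Phi^1$ are $O(|Q|^{-1/2})$. The nonzero frequencies of $\mathcal R'$ outside $G$ are of gate type and contribute $\la1/Z_j$.

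(iv) Write $u=e^{-\bar\Phi_Q}(e^{\bar\Phi_Q}u)$, take the coefficient at $Q$, and use (ii).
\end{proof}

For $R\le|Q|$ we use the truncated envelopes $E_Q^R=P_R\exp(iP_R\phi_Q)$. The same proof and the equation give
\begin{align}
\|e^{\Phi_Q}-E_Q^R\|_Q\la R^{-1}+|Q|^{-1/3},\qquad\|\partial_tE^R_Q\|_Q\la R^{1/100}.\label{env}
\end{align}
For a signed letter $k$ of cycle $j$ let $u^k=z_ke_kE_k^R$ with $R=M_j^{0.3}$. By (iv) and \eqref{letters},
\begin{align}
u=\sum_ku^k+u^\flat,\qquad\Omega(p)|u^\flat_p|\la|p|^{-1-\kappa}\quad\text{for shallow }p.\label{dec}
\end{align}
Together with \eqref{rate}, this yields
\begin{align}
\int\sum_{|l|\le\rho}|l||u_l|\,dt\la1.\label{lip}
\end{align}

\section{A Priori Estimates}

In this section we show that (H0) implies (H1) and (H2)$_V$, and that the letters obey a finite system of differential equations.

Put $c_k=\xi_k^{-1/2}e^{i|k|^2t}z_k$. In the \emph{reduced system}, $\dot c_k$ contains $-i\lambda_kc_k$. Each designed triad $(k,k',K)$, with $K=k+k'$, adds
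\begin{align}
-igc_kc_{k'}\ \text{ to }\dot c_K,\qquad-i\bar gc_K\bar c_{k'}\ \text{ to }\dot c_k,\qquad-i\bar gc_K\bar c_k\ \text{ to }\dot c_{k'},\label{red}
\end{align}
where
$$g=(\xi_k\xi_{k'}\xi_K)^{1/2}e^{2i(k\cdot k')t}\,\Theta,\qquad\Theta=\langle E_k^RE_{k'}^R,E_K^R\rangle,\qquad R=M_j^{0.3}.$$
We omit the triad terms acting on helpers, and those by which main letters act on gates.

By (G6) and the smallness of the mass, $\|\phi_k\|_\infty=o(1)$ as $j_0\to\infty$, uniformly over all letters. Hence
\begin{align}
\Theta=1+o(1),\qquad|\lambda_k|+\int|\dot\Theta|\,dt\la1,\qquad\operatorname*{osc}_{t\ge t_j}\Theta\le\gamma_j^{-1/20}.\label{coef}
\end{align}
The second bound uses \eqref{lip}. The third uses \eqref{env} with $R=\gamma_j^{1/10}$.

\begin{lemma}\label{near}
Assume {\rm(H0)}, {\rm(H1)} and {\rm(H2)}$_\Omega$. For $|p|\ge\Lambda$, the inequalities in {\rm(H2)}$_\Omega$ hold with an extra factor $\frac12|p|^{-\kappa/2}$. For a letter with $|k|\ge\Lambda$, $c_k$ satisfies the integrated reduced system, with the source $(1+o(1))\xi_k^{-1/2}\zeta_k\chi_j'$, up to an error $\eta_k$ such that $\Omega(k)\xi_k^{1/2}|\eta_k|\le|k|^{-1-\kappa}$.
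\end{lemma}

\begin{proof}
For $p$ not shallow the claim follows from (H1) and the bound on the mass. For shallow $p$, the bound on $u_p$ follows from \eqref{dec} and \eqref{letters}. It remains to estimate $z_Q$ for shallow $Q$ with $\xi_Q>0$.

Write $u^2=2g_Qu+(u-g_Q)^2-g_Q^2$. The last term does not reach the spectrum of $\psi_Q$, so Lemma \ref{gauge}(iii) gives
\begin{align}
\dot z_Q+i(|Q|^2+\lambda_Q)z_Q=\tfrac12\langle(u-g_Q)^2,\partial_x\psi_Q\rangle+\langle u,\mathcal E_Q\psi_Q\rangle+\langle F,\psi_Q\rangle .\label{zeq}
\end{align}
All sizes below include the weight, which we distribute by \eqref{tame}. The sums have $\la1$ terms in each dyadic block. By Lemma \ref{gauge}(i), the right side of \eqref{zeq} has size at most $|Q|^{-0.97}$.

\emph{Small terms.} Call a term small if its size is at most $|Q|^{-1-1.6\kappa}$. The term with $\mathcal E_Q$ is small. So is a product of two frequencies of size $S\ge|Q|^2$, whose size is $\la|Q|S^{-1.98}(S/|Q|)^{1.7}$.

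A factor $u^\flat_l$ of gate type gives a term of size $\la M_j^{-1/500}|Q|^{-1+\ep^2}$, which is small. Here we used that, by (G2), the other factor is not a control letter.

We expand all other factors by Lemma \ref{gauge}(iv). The errors are small. So are the products of two amplitudes that are not letters, which have size $\la|Q|^{-1-2\kappa}$.

In each remaining product one factor is a signed letter $k$, of some cycle $j$. If there is a choice, we take the factor of gate type. Failing that, we take the one from the later cycle, and a helper rather than a gate. We truncate the three envelopes at $R=M_j^{0.3}$, with a small error. We obtain terms
\begin{align}
\xi_Q\,h(t)\,z_kz_{Q'},\qquad|Q-Q'-k|\le3M_j^{0.3},\label{mono}
\end{align}
where $h$ is a product of coefficients of truncated envelopes.

Suppose that $k$ is a control letter with $|Q|\la|k|$, and that $Q'$ does not satisfy the condition in (G4)(iii). Then $V_j(Q')\ge Z_j$, so the factor $V(k)\ge Z_j^{1/2}$ is not needed in \eqref{tame}. Such a term is small.

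\emph{Fast terms.} Consider the other terms \eqref{mono} with $|Q|\la|k|$ that are not forced. By (G4)(i) and (iii), their phase is at least $c|k|^{0.99}$. We multiply by $e^{i|Q|^2t}$ and integrate by parts, using \eqref{env} and the bound on \eqref{zeq}. The time integral is $O(|Q|^{-3/2})$. The force at a letter $k\ne Q$ is treated in the same way, since $||Q|^2-|k|^2|\ge|k|^{0.99}$ for $0<|Q-k|\le M_j^{0.3}$, by (G2).

\emph{Gate terms.} Let $k$ be a gate, with $|Q|\approx N_j$, and suppose that the triple is not forced. The coefficient $\xi_Qz_ke^{i\omega(k)t}$ has size $\la\gamma_j^2$, and its derivative has size at most $M_j^{0.04}$.

Split $e^{i\omega(Q')t}z_{Q'}$ into the integral of its fast terms and a remainder. The first part gives a small term. The remainder and its derivative are $O(|Q|^{-1+C\ep^2})$, because $Q'$ is not a control letter. By (G4)(ii), integration by parts bounds its contribution by $M_j^{-0.9}|Q|^{-1+C\ep^2}$.

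\emph{Forced terms.} We have shown that the integrated equation for $z_Q$ consists of the forced terms, up to an error of size $\la|Q|^{-1-1.6\kappa}$. If $Q$ is a letter, Lemma \ref{star} shows that these are the terms \eqref{red}.

Otherwise $Q$ lies in a star containing no letter. On this star the vector $c=(\xi_P^{-1/2}e^{i|P|^2t}z_P)_P$ satisfies
$$c=-i\int\mathcal Ac\,dt+\eta.$$
The matrix $\mathcal A$ is Hermitian. Its diagonal is $(\lambda_P)$, and its entry on the edge $\{P,P+m\}$ is $gc_m$, with $g$ as in \eqref{red}. So the propagator $\mathcal U$ is unitary.

Cutting an edge and using Duhamel's formula shows that $|\mathcal U_{PP'}|$ is at most the product of the integrals $\int|gc_m|\,dt$ along the path from $P'$ to $P$. Each of these integrals, multiplied by $\Omega^Q(m)$, is at most $|Q|^{2\ep^2}$. Since $c=\eta-i\int\mathcal U\mathcal A\eta\,dt$, we obtain $\Omega(Q)|z_Q|\le|Q|^{-1-1.6\kappa+C\ep^2}$.
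\end{proof}

\begin{corollary}\label{weights}
Assume {\rm(H0)}, {\rm(H1)} and {\rm(H2)}$_V$.

{\rm(a)} If $W$ is admissible and {\rm(H2)}$_\Omega$ holds for $|p|\le\Lambda$, then it holds for all $p$, and $W(p)|u_p|\le|p|^{-1/2}$.

{\rm(b)} Part {\rm(a)} applies to $W_R=\min\{R^{\nu^8/2},R^{\len_R/\nu}\}$, where $\len_R(p)=\inf_w(\len w+|p-w|/R)$.

{\rm(c)} We have $\xi_k^{1/2}|\eta_k(t)|\le\gamma_j^{-30}a_k(t)$ for every letter of cycle $j$. If $t\ge0$, then $|u_p(0)|\le|p|^{-c/\ep}$ for $|p|\ge N_{j_0}^2$.
\end{corollary}

\begin{proof}
Part (a) follows from Lemma \ref{near} by continuity in time. Where $\Omega<W$, the last bound is already implied by $|u_p|\le|p|^{-0.99}$. In (b) we take $\Lambda=R^{1/2}$. Then $W_R\le2$ for $|p|\le\Lambda$, and there we use Lemma \ref{near} with $W=1$.

For control letters, the first claim in (c) is Lemma \ref{near} with $W=1$. For a main letter $k$ and a fixed $t$, take
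$$W=\min\{1/b_k(t),\ N_j^{\len'/\nu}\},\qquad\Lambda=N_j^{1/3}.$$
Here $\len'$ is defined like $\len_R$ with $R=N_j^{1/2}$, but using only control letters and main letters of earlier windows. This weight is admissible, since $b_{k'}\le b_k$ for the other letters $k'$. By (G1), $W=1/b_k(t)$ near every word containing a generator of the window of $k$. This gives the bound on $\eta_k$.

Finally, the word of a shallow $p$ contains a generator of size $\approx|p|$. If it is principal, we use its weight $W$ at $t=0$. If it is a control, we use $V$.
\end{proof}

We now turn to the frequencies far from words. Let $\mathcal P(\ell,m,\rho)$ be the statement that, throughout the time interval,
$$|u_p|\le|p|^{1/2}\rho^{-m}\quad\text{whenever}\quad d_\ell(p)\ge\rho .$$

\begin{lemma}\label{far}
Assume {\rm(H0)}, {\rm(H1)} and {\rm(H2)}$_V$. Let $\rho$ be dyadic with $\log\rho\ge\sqrt{j_0}$, and let $\nu^9\le\ell\le\sqrt L$ and $\nu^8/3\le m\le3\nu^{11}$. If $\mathcal P(\ell,m,\rho/\nu^{100})$ holds and
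$$d_\ell(Q_0)\le\rho^{1+2/\nu},\qquad d_{\nu^{100}\ell}(Q_0)\ge\rho,$$
then $|u_{Q_0}|\le|Q_0|^{1/2}\rho^{-m-1}$.
\end{lemma}

\begin{proof}
Put $\mathfrak m=(\rho/\nu^{100})^{-m}\la\rho^{-m}$. We prove that $|u_{Q_0}|\le|Q_0|^{1/2}\rho^{-2}\mathfrak m$.

\emph{Step 1. Very high frequencies.} Suppose that $|Q_0|\ge\rho^{\nu^6}$. Let $\Lambda=\rho^{\nu^4}$ and
$$W=\min\{\mathfrak m^{-1}\Lambda^{-2\nu},\rho^{\mathfrak d/\nu}\},\qquad\mathfrak d(p)=\inf_w\Big(\frac{\len w}{\nu^{50}\ell}+\frac{\nu^{50}|p-w|}\rho\Big).$$
This weight is admissible. We check (H2)$_\Omega$ for $|p|\le\Lambda$. If $\mathfrak d(p)\le2$, then $W(p)\le2|p|^{4/\nu}$, and Lemma \ref{near} with $W=1$ suffices. If $\mathfrak d(p)>2$, every monomial in the expansion of $z_p$ from Lemma \ref{gauge}(ii) has a factor to which $\mathcal P$ applies. So $|u_p|,|z_p|\le\Lambda^2\mathfrak m$, which suffices too. Since $\mathfrak d(Q_0)\ge\nu^{50}$, Corollary \ref{weights}(a) gives the claim.

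\emph{Step 2. A linear system.} Now let $|Q_0|\le\rho^{\nu^6}$. Let $f$ be the sum of the waves $u_le_l$ with $\sup_t|u_l|\ge\rho^{-\nu^7}$, and let $v=u-f$. By (H1), the spectrum of $f$ is within $\rho^{1/\nu}$ of $\cW_L$, so it has $\la1$ points. By Corollary \ref{weights}(b) with $R=\rho^{0.4}$, it is also within $\nu^9\rho^{0.4}$ of $\cW_{\nu^9}$.

Call $Q$ a \emph{site} if it is within $\rho/2$ of $Q_0+\cW_{\nu^{70}}$. At a site, $f$, $f^2$ and $F$ have no coefficient, and $|v_Q|\le|Q|^{1/2}\mathfrak m$. In each term of $(v^2)_Q$, $\mathcal P$ applies to one factor. Hence, for sites with $|Q|\le\rho^{2\nu^6}$,
$$\dot v_Q=-i\omega(Q)v_Q-i\xi_Q(fv)_Q+O(\rho^{-c\nu^7}\mathfrak m).$$

Let $D$ be a large absolute constant. By (G5) and the pigeonhole principle, there is $\tau\in[\ep^{3/2},C\ep^{3/2}]$ such that, with
$$r=\rho^{1-D\tau},\qquad r_-=\rho^{1-D^2\tau},$$
no struck cycle has $N_j$ or $M_j$ in $[r_-\rho^{-\tau},\rho^{1-\tau/2}]$. Choose $\rho_*\in[\rho^{1+\tau},2\rho^{1+\tau}]$ at distance at least $\rho$ from the moduli of all sites.

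For $|Q|>\rho_*$ we apply Lemma \ref{gauge}, with $g_Q$ and $\Phi^1$ restricted to the spectrum of $f$, and put $c_Q=|\xi_Q|^{-1/2}\langle v,\psi_Q\rangle$. For $|Q|<\rho_*$ we put $c_Q=|\xi_Q|^{-1/2}v_Q$, $g_Q=0$ and $E_Q^R=1$. We insert \eqref{dec}, with envelopes computed from $f$, and iterate Lemma \ref{gauge}(iv). For any $A=C_\ep$ we obtain
\begin{align}
\dot c=-i\omega c-i\mathcal Vc+O(\rho^{-A}\mathfrak m).\label{lin}
\end{align}
Apart from the real diagonal entries $\pm\lambda_Q$, the main entries of $\mathcal V$ are
\begin{align}
\sgn(\xi_Q)|\xi_Q\xi_{Q'}|^{1/2}\langle u^ke_{Q'}E_{Q'}^R,e_QE_Q^R\rangle,\label{entry}
\end{align}
with the frequencies of $g_Q$ removed from $u^k$. Call cycle $j$ \emph{late} if $N_j>\rho^{\ep^{-5}}$. We truncate all three envelopes at $R=M_j^{0.3}$, except that for main letters that are not late we take $R=\min\{M_j^{0.3},\rho^{1/2}\}$. The entries fall into four classes.

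(a) \emph{Low entries} come from the frequencies $|l|\le r_-$ of $f$, acting on sites with $|Q|<\rho_*$. These frequencies are excluded from the other classes at such sites.

(b) \emph{Small entries} have time integral at most $\rho^{-\tau/3}$. They come from $u^\flat$, from the errors in Lemma \ref{gauge} and \eqref{env}, and from control letters other than gates acting on sites with $|Q|\approx N_j$. For $u^\flat$ we use $D^2\tau\ll\kappa$. By \eqref{rate}, the entries of a main letter $k$ are also small when $\min\{|Q|,|Q'|\}\le|k|\rho^{-\tau}$. For late letters we replace this last condition by $\min\{|Q|,|Q'|\}\le|k|^{1/2}$.

(c) \emph{Resonant entries} are the following among the remaining entries \eqref{entry}, for cycles that are not late.
\begin{itemize}
\item $k$ is main, and $Q'$ and $Q$ are within $r$ of the resonant curves of $k$ and $-k$, respectively.
\item $k$ is a gate with $M_j>r_-$, the same conditions hold, and $Q=Q'+k$.
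\item $k$ is a gate with $M_j\le r_-$, and $|(Q+Q')\cdot k|\le M_j^{1/2}|Q+Q'|$.
\end{itemize}
In these cases no frequency of $u^k$ belongs to $g_Q$ or to $g_{Q'}$. So the resonant entries with $\xi_Q\xi_{Q'}>0$ form a Hermitian matrix.

(d) \emph{Oscillating entries} are the rest. For a main letter that is not late, the phase is at least $c|k|r$. For a gate that is not late it is at least $M_j^{0.99}$; when $M_j>r_-$ and $Q\ne Q'+k$, this follows by applying (G4)(ii) to a word within $\rho^2$ of $Q'$. For late cycles (G4) applies directly, since $\rho^2\le H_j^c$. No forced triple occurs, because by (G1) a site made of late letters would belong to $\cW_{\nu^{80}\ell}$.

The entries of $\mathcal V$ are at most $\rho^{1+2\tau}$ in the rows $|Q|<\rho_*$, and at most $|Q|^{C\ep^2}$ in the others. Hence one integration by parts in time turns the oscillating entries into small entries and small boundary terms.

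If $|Q|\ge\frac12\rho^{\ep^{-6}}$, only late letters occur in the row of $Q$. Every entry other than $\pm\lambda_Q$ then gains $|Q|^{-\ep^2}$. Duhamel's formula and Lemma \ref{gauge}(iv) prove the claim for $|Q_0|\ge\rho^{\ep^{-6}}$. From now on $|Q_0|<\rho^{\ep^{-6}}$.

\emph{Step 3. Resonant chains are short.} Identify a partner with its principal letter when $M_j\le r_-$. Join two points $X$ and $X+k$ of $Q_0+\cW_{\nu^{70}}$ when the following hold:
\begin{itemize}
\item $\pm k$ is a main letter or a gate of a struck cycle $j$, and $|k|\ge\rho^{1-\tau}$;
\item $X$ is within $r\log^3\rho$ of a resonant curve of $k$;
\item $|X|$ and $|X+k|$ are within a factor $\rho^{3\tau}$ of $N_j$.
\end{itemize}
We claim that the components of this graph have bounded size. The degree is bounded by (G5), so it suffices to exclude a simple path of some large fixed length. We take $D$ large compared with that length.

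Suppose first that all cycles on the path have $M_j\le r_-$. By (G1), the letters, the vertices and their mutual distances are all within a factor $\rho^{C\tau}$ of some $S\ge\rho$. The tolerance is at most $S\rho^{-(D-1)\tau}$. By the pigeonhole principle, some sequence of three consecutive letters and curves occurs at three different places. So each of the three curves, suitably translated, passes near the same three well separated points.

If one curve is a circle, these points determine it. The adjacent edge then has the same circle at the common vertex. It is therefore the same edge, which is impossible. So all three curves are parallel lines. Each edge then joins a point of the common line through the origin to a point off that line, along the normal. The second point determines the first, so it cannot be an interior vertex. This is impossible for three edges.

Suppose next that the cycles on the path have $M_j\ge\rho^{1-\tau/2}$. Ignoring gates, and taking a tolerance $\rho^{C\tau}M_j$, the previous argument shows that the principal parts of the vertices take boundedly many values. So some sequence of five edges occurs twice, translated by a nonzero combination $w$ of gates. As $|w|\ge\rho^{1-\tau}$, the five normals are parallel up to $O(\rho^{-\tau})$.

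By (G3), a vertex on a circle is close to a designed leg, and the normal there is the difference of the two legs. This is not parallel to the normal of a line, or of another designed circle through that leg. Also, away from $0$ and $\pm k$, the curves of $k$ and of its partner are at least $M_j\rho^{-C\tau}$ apart. So again all the curves are parallel lines. The off-line end of a main edge has only one neighbour along such lines, so the three middle edges belong to a gate. This is impossible as before, and the claim follows.

\emph{Step 4. The weight.} A \emph{jump} from $X$ adds a word of length at most $A\nu$ and modulus at most $|X|\rho^A$. Let $n(X)$ be the least number of jumps needed to reach $X$ from $Q_0$, when the edges of Step 3 are free. By Step 3, the points with $n(X)\le A$ lie in $Q_0+\cW_{\nu^2}$ and have modulus at most $\rho^{C_\ep}$.

Consider the $\la1$ arcs of radius $\theta=\rho^{-3D\tau}$ around the directions orthogonal to the frequencies $|l|\le r_-$ of $f$. Choose a smooth map $\varsigma$ of the circle that is constant on each arc, with $|\varsigma-\mathrm{id}|\la\theta$ and $|\varsigma^{(i)}|\la\theta^{1-i}$ for $i=1,2$. Put $\pi(p)=|p|e^{i\varsigma(\arg p)}$ for $|p|<\rho_*$, and $\pi(p)=p$ otherwise. Define
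$$U(p)=\sum_{n(X)\le A}\rho^{-\ep^2n(X)}e^{-\langle(\pi(p)-X)/r\rangle},\qquad I(t)=\sum_{Q\text{ site}}U(Q)|c_Q|^2 ,$$
where $\langle q\rangle=(1+|q|^2)^{1/2}$. Only the sites within $r\log^2\rho$ of these points $X$ matter. There each row and column of $\mathcal V$ has $\la1$ relevant entries.

\emph{Step 5. The energy estimate.} We compute $\dot I$ from \eqref{lin}.

By Corollary \ref{weights}(b), an entry is $O(\rho^{-A/4})$ unless $Q-Q'$ is a jump up to $O(\rho^{1/2})$. Across a jump, $U$ changes by a factor at most $C\rho^{\ep^2}$, up to an additive error $\rho^{1-\ep^2A}$. In the error terms we use $|c_Q|\le\rho\,\mathfrak m$. Since $\ep^2\ll\tau$, the small and oscillating entries contribute at most
\begin{align}
o(1)\sup_{s\le t}I(s)+\rho^{C-\ep^2A/2}\mathfrak m^2\label{ok}
\end{align}
to $I(t)$.

A resonant entry either follows an edge of Step 3, up to a shift $O(r_-)$, or is itself such a shift. The function $n$ is constant along edges. So $U(Q)=U(Q')(1+O(\rho^{-D\tau}))$, up to a negligible error, while the time integral of the entry is at most $\rho^{4\tau}$. Hence the Hermitian part also contributes \eqref{ok}.

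The other resonant entries have $\xi_Q\xi_{Q'}<0$. Then $|\xi_Q|+|\xi_{Q'}|\le2|k|$, and $k$ is a main letter of a struck cycle. By Lemma \ref{gauge}(ii), the Gram matrix of the waves $e_QE^R_Q$ is the identity up to $o(1)$ in norm. Also $\|u^k\|_\infty\le Ca_k$. The resonance conditions restrict $Q$ and $Q'$ separately, so these entries define an operator of norm at most $C|k|a_k$.

It remains to treat the low entries
$$\mathcal V_{pq}=\sgn(\xi_p)|\xi_p\xi_q|^{1/2}u_l,\qquad l=p-q.$$
If $\xi_p\xi_q<0$, the entry is at most $|l||u_l|$ and the phase is at least $c\rho^2$. Integration by parts and \eqref{lip} give \eqref{ok}.

The entries with $\xi_p\xi_q>0$ form a Hermitian matrix $\mathcal V^0$. Put
$$\mathcal B_{pq}=\beta(p,q)\mathcal V^0_{pq},\qquad\beta(p,q)=\frac{U(p)-U(q)}{\omega(p)-\omega(q)} .$$
Where $|p\cdot l|\le\theta|p||l|/2$ the weight is radial, so $\beta$ extends smoothly. Elsewhere the denominator is at least $c\theta\rho|l|$. Therefore
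$$|\beta|\la\frac U{\rho r\theta},\qquad|\nabla_p\beta(p,p-l)|\le\rho^{-3+CD\tau}U .$$
Since $[\omega,\mathcal B]=[U,\mathcal V^0]$, adding $\langle\mathcal Bc,c\rangle=o(I)$ to $I$ cancels the contribution of $\mathcal V^0$.

Three new terms appear. By \eqref{lip}, the time integral of $\dot{\mathcal B}$ is $\la U\rho^\tau r_-/(r\theta)\le\rho^{-\tau}U$. The products of $\mathcal B$ with $\mathcal V-\mathcal V^0$ are $O(\rho^{-1/2}U)$. Finally, for $\xi_p>0$ and $q=p-l-l'$, the commutator $[\mathcal B,\mathcal V^0]$ is a sum of terms
$$(\xi_p\xi_q)^{1/2}u_lu_{l'}\big(\beta(p,p-l)\,\xi^+_{p-l}-\beta(p-l',q)\,\xi^+_{p-l'}\big).$$
As $\xi^+=\max\{\xi,0\}$ is Lipschitz, each is at most $\rho^{-1/2}(|l|+|l'|)|u_l||u_{l'}|U$. So the low entries contribute \eqref{ok} as well.

Since $I(-1)=0$, we have proved
$$I(t)\le\tfrac12\sup_{s\le t}I(s)+C\int_{-1}^t\sum_k|k|a_k\,I\,ds+\rho^{C-\ep^2A/2}\mathfrak m^2,$$
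where $k$ runs over the main letters of the struck cycles. By (G5) and \eqref{rate}, Gronwall's inequality loses a factor $\rho^{C_\ep}$ that does not depend on $A$. We choose $A$ large and obtain $I\le\rho^{-20}\mathfrak m^2$. This proves the claim, after using Lemma \ref{gauge}(iv) if $|Q_0|>\rho_*$.
\end{proof}

\begin{corollary}\label{boot}
As long as {\rm(H0)} holds and $t\le T$, the solution of \eqref{forced} remains smooth and satisfies {\rm(H1)} and {\rm(H2)}$_V$.
\end{corollary}

\begin{proof}
Lemma \ref{near} improves (H2)$_V$. We improve (H1) by a factor $1/2$. If $\rho^{\nu^{11}}\le N_{j_0}^{1/4}$, the bound on the mass suffices. Otherwise we start from $\mathcal P(\nu^9,\nu^8/3,\cdot)$, which follows from Corollary \ref{weights}(b).

Suppose that $\mathcal P(\ell,m,\cdot)$ holds at the radii in $[\rho^{1/2},\rho^2]$. Let $\ell_i=\nu^{100i}\ell$, and suppose that $d_{\ell_i}(Q)\ge\rho$ for $i=\lceil2\nu\rceil$. If $d_\ell(Q)\ge\rho^2$, then $|u_Q|\le|Q|^{1/2}\rho^{-2m}$. Otherwise some $i<2\nu$ satisfies $d_{\ell_i}(Q)\le d_{\ell_{i+1}}(Q)^{1+1/\nu}$. Then Lemma \ref{far} applies, at the largest dyadic radius not exceeding $d_{\ell_{i+1}}(Q)$. In both cases we obtain $\mathcal P(\ell_{\lceil2\nu\rceil},m+1,\rho)$. At radii that are not dyadic this gives the exponent $m+\frac12$.

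After $O(\nu^{11})$ steps we reach $m=3\nu^{11}$, with words of length at most $\exp(C\nu^{13})\le\sqrt L$. Together with $|u_p|\le|p|^{-1/2}$, this improves (H1).

The corollary follows by continuity. There are finitely many shallow points, so (H2)$_V$ bounds $\|u\|_{W^{1,\infty}}$.
\end{proof}

\section{Proof of Theorem \ref{TP}}

We first solve the reduced system with prescribed coefficients and errors, and then choose the $\zeta_k$ by a fixed point argument.

For a window of decays $[t',t'']$ in cycle $j$, put $t^*=t''-\gamma_j^{-1}\log\log j$. To make the system triangular, we treat two kinds of terms as prescribed functions:
\begin{itemize}
\item the action of a decay on its parent, before the time $t^*$ of its window;
\item the action of the two merging triads on $a,b,a',b'$, before the merging window.
\end{itemize}
An \emph{input} on $[0,t_{J+1}]$ consists of continuous functions $\Theta,\lambda_k$ satisfying \eqref{coef}, continuous errors with $\eta_k(0)=0$ and $\xi_k^{1/2}|\eta_k|\le2\gamma_j^{-30}a_k$, and these prescribed terms. Each prescribed term is bounded by its size when every $|z_k|$ equals $3a_k$. The inputs form a convex set. We give it the uniform topology, applied to the primitives of the prescribed terms. Let $\alpha_j=\gamma_jN_j^{-3/2}$.

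\begin{lemma}\label{ode}
For suitable constants $C_1,C_2,\mu$, the reduced system has, for every input, a solution with $\xi_k^{1/2}|c_k|\le a_k/4$ that depends continuously on the input. At each time in $[t_j,t_{j+1}]$, some main letter of size $\sim N_j$ has $|c_k|\ge c\alpha_j$.
\end{lemma}

\begin{proof}
\emph{The gates.} A gate $l$ couples $k$ to its partner through a Hermitian matrix with off-diagonal entry $gc_l$. Call the gate \emph{open} when $|gc_l|\le j^{-100}\gamma_j$, and \emph{closed} when $|gc_l|=(1+o(1))C_lj^{100}\gamma_j$. We choose the constants $C_l$ so that the values for two members of a triad differ by a factor at least $10$.

On $[t_j,T]$ we want the following schedule.
\begin{itemize}
\item The gates of $k_2$ and $k_i^\pm$ are open until the end of the window in which these letters decay. The gate of $k_2'$ is open until the end of stage 2.
\item The gate of $b$ is open until the end of the merging window.
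\item The gate of $K_{j+1}$ is open during the merging window and the next window.
\end{itemize}
At all other times these gates are closed, and the gate of $K'_{j+1}$ is always closed. Each switch takes the next $j^{-20}/\gamma_j$ units of time.

Represent the schedule by a smooth function of period $j^2/\gamma_j$. Its Fourier series, truncated at degree $j^{23}$, has an error smaller than any power of $1/j$. After multiplication by a character, it has the frequencies listed in \eqref{detune}. At time $t_j$ we choose $c_l$ equal to the value of this series. We fix each $c_{p_h}$ at one tenth of its allowed size, and choose $c_{p_h'}$ so that $-igc_{p_h}c_{p_h'}$ matches the derivative of the $h$-th term.

By \eqref{detune} and \eqref{coef}, the gate follows the series on $[t_j,T]$ with relative error $\gamma_j^{-c}$. On $[0,t_j]$, integration by parts and \eqref{coef} give $\xi_l^{1/2}|c_l|\la\gamma_j/N_j$. So the required bounds hold for all control letters.

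\emph{Closed triads.} Suppose that a triad of principal letters has a member whose gate is closed. Diagonalize the $2\times2$ matrices of the closed gates, treating the errors $\gamma_j^{-c}$ as perturbations. The eigenvectors vary at a rate at most $j^{30}\gamma_j$. Every term of the triad then oscillates at a frequency at least $cj^{100}\gamma_j$, because the strongest gate dominates. By integration by parts, its total effect up to time $T$ is $O(j^{-50})$ relative to the $a_k$. A switch contributes $O(j^{-20})$. By the schedule, every such triad is closed after its window, and the merging triads are also closed between $t_j$ and the merging window.

\emph{A window of decays.} We start with $c_{K_{j_0}}(0)=1.2\,\alpha_{j_0}$ and zero partner, and proceed window by window. Measure amplitudes in units of $\alpha_j$ and time in units of $1/\gamma_j$. Let $X$ be the parent, and let $(x_i,y_i)$ be the one or two pairs into which it decays.

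Up to $t^*$, $X$ is already determined, and it is constant up to $o(1)$ on $[t',t^*]$. Let $P=|X(t^*)|$. After constant rotations of the phases, the system on the window is, up to small errors,
\begin{align}
\dot X=-\sum_ig_ix_iy_i,\qquad\dot x_i=g_iX\bar y_i,\qquad\dot y_i=g_iX\bar x_i,\qquad g_i\sim1 .\label{model}
\end{align}
It has the solution
$$x_i^0=y_i^0=\beta_ie^{g_i\varphi},\qquad\dot\varphi=X^0=\Big(P^2-\sum_i(x_i^0)^2\Big)^{1/2},\qquad\varphi(t'')=0.$$
In stage 1 we have $1.1\le P\le1.3$ and take $\beta_1=1$. In the other stages we take equal $\beta_i$ with $\sum\beta_i^2=(1-\sigma^2)P^2$. We fix $\mu$ so that always $g_iX^0\ge3\mu$. Note that $x_i^0(t^*)\ge(\log j)^{-C}$.

Before $t^*$, the equations for $x_i,y_i$ and their partners are linear. We impose that the partners and $x_i-\bar y_i$ vanish at $t'$, and that $x_i+\bar y_i=2x_i^0$ at $t^*$. We integrate the unstable component backward and the others forward. This is a contraction in the uniform norm with weight
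$$j^{-9}b_k(t)+x_i^0(t^*)e^{2\mu(t-t^*)} .$$
It gives $x_i,y_i=(1+o(1))x_i^0$ at $t^*$, and values $O(j^{-9}b_k)$ at $t'$. The latter bound persists backward to $t=0$, because the gates act unitarily and $\int_0^{t'}|X|\le C$.

After $t^*$ we solve forward. Let $\Delta$ be the running maximum of $|x_i/x_i^0-1|$ and $|y_i/x_i^0-1|$. For $X=X^0$, the equations of these ratios are non-expanding. Hence \eqref{model} gives
$$\Delta(t)\le o(1)+C\int_{t^*}^t\int_{t^*}^s\sum_i(x_i^0)^2\Delta$$
as long as $\Delta\le1$. The double integral of $(x_i^0)^2$ is bounded, so $\Delta=o(1)$. Thus each daughter ends the window with modulus $(1+o(1))\beta_i$, and its triad is then closed.

\emph{The merging window.} We give $K_{j+1}$, $K'_{j+1}$ and their partners zero initial values. Before the last window of decays, their forcing is a product of two seeds. During that window their gates are closed. So they obey the reduced bounds $a_k$.

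At the start of the merging window, $|c_a|$ and $|c_b|$ agree up to $o(1)$ and equal $2^{-1/2}(1+O(\sigma))$. Only the triad $(a,b,K_{j+1})$ is open. With $P=|c_a|$, its solution is $|c_{K_{j+1}}|=P\tanh(gPt)+o(1)$. For $C_1$ large, \eqref{growth} and $\gamma_{j+1}/\gamma_j\to1$ give, in the original units,
$$|c_{K_{j+1}}(t_{j+1})|=2^{-1/2}(1+O(\sigma))\,\alpha_j=2^{1/4}(1+O(\sigma))\,\alpha_{j+1}.$$
Since $1.1<2^{1/4}<1.3$, the induction continues. The bounds $a_k/4$ hold for $C_2$ large, and every step depends continuously on the input.
\end{proof}

\subsection{Choice of the initial datum}
Fix $J$, and let $\zeta$ range over the polydisc $|\zeta_k|\le a_k(0)/2$. We use Corollaries \ref{boot} and \ref{weights}(c). Before the force acts on a cycle, its amplitudes are $O(\gamma_j^{-20}a_k)$. The force acts for a time $\gamma_j^{-20}$, during which the triad terms are negligible. Hence
$$|z_k|\le\tfrac34a_k\ \text{ on }[-1,0],\qquad|z_k(0)-\zeta_k|\le a_k(0)/10.$$

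For $\varrho\in[1,2]$, let $\tau_\varrho$ be the first time at which some $|z_k|$ equals $\varrho a_k$, or $t_{J+1}$ if there is none. Consider the coefficients $\Theta,\lambda_k$, the errors $\eta_k-\eta_k(0)$, and the primitives of the prescribed terms, all computed from $u$. Stop them at $\tau_\varrho$ and average over $\varrho$. The result is an input, because the $a_k$ are nondecreasing. It depends continuously on $\zeta$, since $\tau_\varrho$ is continuous at a given $\zeta$ for all but countably many $\varrho$.

Let $\tilde c$ be the solution given by Lemma \ref{ode}. The map
$$\zeta\longmapsto\big(\zeta_k-z_k(0)+\xi_k^{1/2}\tilde c_k(0)\big)_k$$
is continuous and sends the polydisc into itself. By Brouwer's theorem it has a fixed point.

At this point $c$ and $\tilde c$ have the same initial value and solve the same integral equations on $[0,\tau_1]$. So they coincide there, and $|z_k|\le a_k/4$. Hence $\tau_1=t_{J+1}$. We have obtained a smooth solution $u^J$ of the equation in \eqref{BO} on $[0,t_{J+1}]$, satisfying all the estimates of section 5 uniformly in $J$.

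\subsection{Passage to the limit}
Since $\ep\to0$ at high frequencies, Corollary \ref{weights}(c) shows that $u^J(0)$ is bounded in every $H^s$. Along a subsequence it converges in $H^\infty$ to a real function $u_0$ with zero mean in $x$.

For each $t<T$ the series $\sum_k|k|a_k(t)$ converges. By \eqref{dec} and (H2)$_V$, $\|u^J\|_{W^{1,\infty}}$ is therefore bounded on $[0,t]$, uniformly in $J$. So the solution $u$ of \eqref{BO} belongs to $C([0,T);H^\infty)$, and $u^J\to u$ on compact subintervals.

For $t\in[t_j,t_{j+1}]$, Lemma \ref{ode} gives a letter $k$ with $|\langle u^J,\psi_k\rangle|\ge c\gamma_j/N_j$. Up to a negligible error, the spectrum of $\psi_k$ lies in $\xi\ge cN_j$. Thus $\|\partial_xu(t)\|_{L^2}\ge c\gamma_j$, which tends to infinity.

Finally, \eqref{dec}, (H2)$_V$ and the bound on the mass show that $\sum|p||u^\flat_p|=o(1)$ as $j_0\to\infty$. The control letters also contribute $o(1)$ to this sum. The main letters have $\xi_k\sim N_j$. Hence, for $0\le s<1$ and $t<T$,
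$$\|D_x^{-1/2}\nabla u(t)\|_{L^2}+\sum_p|p|^s|u_p(t)|\le o(1)+C\sum_{j\ge j_0-1}\gamma_j\big(N_j^{-1/2}+N_j^{s-1}\big).$$
Since $\gamma_j=N_j^{o(1)}$, the series converges for every $s<1$. For $s=s_0$ it tends to zero as $j_0\to\infty$, and so does $T$. This proves Theorem \ref{TP}. \qed

\end{document}
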